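\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tam}{\operatorname{Tam}}

\begin{document}
\title{Hecke translates on Shimura curves and products of valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that coprime positive integers with $a+b=c$ satisfy $d(abc)\ll_\epsilon\rad(abc)^{3/2+\epsilon}$, improving Pasten's exponent $8/3$. For every elliptic curve over $\Q$ of conductor $N$, the product of the exponents of the minimal discriminant and the Tamagawa product are $O_\epsilon(N^{9/4+\epsilon})$. This exponent drops to $3/2$ when the denominator of the $j$-invariant has an even number of prime factors. The main ingredient is a lower bound for integral modular forms on Shimura curves whose exponent is optimal among bounds valid in all weights. It is obtained by intersecting two Hecke translates of a form.
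\end{abstract}
\maketitle

\section{Introduction}

In \cite{P}, Pasten compared modular and Shimura curve parametrizations of an elliptic curve in order to bound products of $p$-adic valuations by a power of the conductor. We improve his results in three respects.

(1)\quad \emph{$abc$ triples.} The exponent $8/3$ becomes $3/2$.

(2)\quad \emph{Elliptic curves.} The exponent $11/2$ becomes $9/4$ in the worst case, and $3/2$ if one prime may be omitted. No restriction on additive reduction is needed.

(3)\quad \emph{Integral forms.} In squarefree level $N=DM$, the lower bound $N^{-5/6-\epsilon}M^{-1/2}$ for the Petersson norm becomes $N^{-1/4-\epsilon}$.

\subsection{The problem}
Let $E/\Q$ be an elliptic curve with conductor $N$ and Tamagawa product $\Tam(E)$, and let $\Delta_E$ be the absolute value of its minimal discriminant. Put
$$P(E)=\prod_{p\mid N}v_p(\Delta_E).$$
Szpiro's conjecture implies the following.

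\begin{conjecture}[Folklore; cf.\ {\cite[\S1.4]{P}}]\label{Conj}
Both $P(E)$ and $\Tam(E)$ are $O_\epsilon(N^\epsilon)$.
\end{conjecture}

For semistable curves, Pasten \cite[\S16]{P} proved the bound $N^{11/2+\epsilon}$, and $N^{8/3+\epsilon}$ when $N$ has many prime factors. His bound $N^{11/2+\epsilon}$ for $\Tam(E)$ also allows additive reduction at a fixed finite set of primes, if there are two multiplicative primes. For $abc$ triples he proved $d(abc)\ll_\epsilon\rad(abc)^{8/3+\epsilon}$, where $d$ counts divisors and $\rad$ is the radical. We know of no smaller exponents in the published literature.

\subsection{Results on Shimura curves}
A factorization $N=DM$ is \emph{admissible} if $(D,M)=1$ and $D$ is a product of an even number of distinct primes. Following \cite{P}, let $\mathcal S_2^D(M)$ be the group of weight $2$ forms on the Shimura curve $X_0^D(M)$ which extend to differentials on the smooth locus of its standard model over $\Z$.

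\begin{theorem}[Norms of integral forms; cf.\ Corollary \ref{CorNorm}]\label{IntroNorm}
There is an absolute constant $C$ such that, for $N=DM$ squarefree and admissible with $D>1$, every non-zero element of $\mathcal S_2^D(M)$ has (non-normalized) Petersson norm at least $N^{-1/4}(\log N)^{-C}$.
\end{theorem}

This is a case of Theorem \ref{ThmLower}, which treats all levels $M$ and all even weights. In that generality the exponent is optimal (Proposition \ref{PropSharp}).

The argument of \cite{P} evaluates a form at a Heegner point, whose discriminant must be large in order to avoid the zeros of the form. We instead pull the form back by the two degeneracy maps at an auxiliary prime $\ell$. Each component of the $\ell$-isogeny graph has at most one cycle, so the two pull-backs share at most a proportion $2/(\ell+1)$ of their zeros. Their arithmetic intersection then bounds the form from below in terms of the self-intersection of the Hodge bundle, which is known.

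\subsection{Products of valuations}
Our main results are the following.

\begin{theorem}[$abc$ triples; cf.\ \S\ref{SecABC}]\label{ThmABC}
Let $\epsilon>0$. For all coprime positive integers with $a+b=c$,
$$\prod_{p\mid abc}v_p(abc)\le d(abc)\ll_\epsilon\rad(abc)^{\frac32+\epsilon}.$$
\end{theorem}

\begin{theorem}[All elliptic curves; cf.\ \S\ref{SecAll}]\label{ThmE}
Let $\epsilon>0$. Let $E/\Q$ be any elliptic curve, of conductor $N$, and let $n$ be the number of primes dividing the denominator of $j(E)$. Then
$$P(E),\ \Tam(E)\ll_\epsilon N^{\theta(n)+\epsilon},\qquad
\theta(n)=\begin{cases}\frac32&\text{if $n$ is even or $n=1$},\\[2pt] \frac32\cdot\frac n{n-1}&\text{if $n\ge3$ is odd}.\end{cases}$$
In particular, both quantities are always $O_\epsilon(N^{9/4+\epsilon})$.
\end{theorem}

We do not prove Conjecture \ref{Conj}. By Proposition \ref{PropSharp}, going below $3/2$ along these lines would require a lower bound that does not hold uniformly in the weight. The loss for odd $n$ arises because $D$ must have an even number of prime factors.

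\subsection{Other references}
R.~Zhang \cite{RZ} has proposed a subexponential $abc$ bound, and Pasten \cite{P2} has shown that $\log c\le R^{O(1/\log\log R)}$ with $R=\rad(abc)$. These results concern individual exponents. They give a polynomial bound for $d(abc)$ only when $abc$ has $O(\log\log R)$ prime factors, and \cite{P2} uses the product bound of \cite{P} as an input.

The overall strategy of comparing modular degrees is Pasten's. Our intersection argument is in the spirit of S.~Zhang's inequalities for successive minima \cite{SZ}. For the effect of Hecke correspondences on heights, see \cite{Au}.

To allow arbitrary additive reduction we need two further inputs. The first is the theorem of Chi, Liu and Nie \cite{CLN} on the Manin constant. For Theorem \ref{ThmABC}, and for curves semistable outside a fixed finite set, it can be replaced by \cite[Corollary 10.2]{P}. The second is a bound for cokernels on component groups, which we prove in Section \ref{SecRT}. Such cokernels are studied under various hypotheses in \cite{RT,PR,P,BKM,Ha}. Our proof borrows the Kummer map on supersingular divisors from Bertolini and Darmon \cite{BD}, and the use of auxiliary level-raising primes from Ribet and Helm (see \cite{He}).

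\section{General notation}

Implicit constants are absolute unless a subscript indicates otherwise, and $C$ denotes an absolute constant which may change from line to line. We write $\omega(N)$ for the number of primes dividing $N$, so that $C^{\omega(N)}\ll_\epsilon N^\epsilon$. The upper half plane is $\mathfrak h$. Statements in \cite{P} are numbered as in the arXiv version.

Let $E/\Q$ have conductor $N=DM$, with the factorization admissible. The Jacobian $J_0^D(M)$ has an optimal quotient $q:J_0^D(M)\to A_{D,M}$ isogenous to $E$, and $qq^\vee$ is multiplication by a positive integer $\delta_{D,M}$. The Faltings height is normalized by
$$e^{-2h(E)}=\frac i2\int_{E(\C)}\omega_E\wedge\bar\omega_E,$$
where $\omega_E$ is a N\'eron differential. Within an isogeny class, $h$ varies by $O(1)$. At a multiplicative prime, $v_p(\Delta)$ varies by a factor of at most $163$ \cite[\S3, Lemma 6.8]{P}.

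The invariants of a minimal equation satisfy
\begin{equation}\label{EqMin}
\min\{v_p(c_4)/4,\ v_p(c_6)/6\}<1+v_p(6).
\end{equation}
Otherwise $y^2=x^3-\frac{c_4}{48p^4}x-\frac{c_6}{864p^6}$ would be a $p$-integral equation with smaller discriminant.

\section{The Ribet--Takahashi formula with arbitrary reduction}\label{SecRT}

\subsection{The formula}
\begin{theorem}\label{ThmRT}
For every $E/\Q$ and every admissible factorization $N=DM$ of its conductor,
$$\log\frac{\delta_{1,N}}{\delta_{D,M}}=\sum_{p\mid D}\log v_p(\Delta_E)+O(\omega(D)).$$
\end{theorem}

Let $i_p(D,M)$ and $j_p(D,M)$ be the orders of the image and of the cokernel of the map of geometric component groups $\Phi_p(J_0^D(M))\to\Phi_p(A_{D,M})$. If $D=D_0pr$ with $p,r$ prime, then by \cite[Theorem 2]{RT} and \cite[Proposition 6.13]{P},
\begin{equation}\label{EqRT}
\frac{\delta_{D_0,prM}}{\delta_{D,M}}=\frac{v_p(\Delta_{A_{D_0,prM}})\,v_r(\Delta_{A_{D,M}})}{i_p(D_0,prM)^2\,j_r(D,M)^2}.
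\end{equation}
Moreover, $i_p(D_0,prM)$ divides $s+1-a_s(E)$ for all primes $s\nmid N$ \cite[proof of Lemma 6.14]{P}.

By Katz \cite[Theorem 2]{Ka}, an integer dividing almost all the numbers $s+1-a_s(E)$ divides the order of the rational torsion of some isogenous curve. Mazur's torsion theorem \cite{Ma} then shows that
\begin{equation}\label{EqKatz}
\text{an integer dividing $s+1-a_s(E)$ for almost all primes $s$ is at most $16$.}
\end{equation}
Hence $i_p(D_0,prM)\le16$. Theorem \ref{ThmRT} now follows by iterating \eqref{EqRT} and using the next result.

\begin{proposition}\label{PropCoker}
For $p\mid D$ we have $j_p(D,M)\ll1$.
\end{proposition}

\subsection{Set-up for the proof}
Write $J=J_0^D(M)$, $A=A_{D,M}$ and $j=j_p(D,M)$. It is known that $j$ divides $p-1$ if $p$ is odd, and divides $2$ if $p=2$ (\cite{PR}, \cite[Lemma 6.18]{P}). So we fix a prime $\ell\ne p$ dividing $j$ and bound $k=v_\ell(j)$.

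Put $V=T_\ell J$ and $U=T_\ell A$. The map $q:V\to U$ is onto, by optimality. Let $\nu=\iota-1$, where $\iota$ is an inertia element at $p$ generating the $\ell$-part of tame inertia. Both $J$ and $A$ have purely toric reduction at $p$. The $\ell$-parts of their component groups are therefore, functorially, $\ker(\nu|V)/\nu V$ and $\ker(\nu|U)/\nu U$ \cite[\S11]{SGA}. Since $\ker(\nu|U)\simeq\Z_\ell$, we get
\begin{equation}\label{EqToric}
q(\ker(\nu|V))\subseteq\ell^kU.
\end{equation}

Let $c\in G_\Q$ be a complex conjugation. Given $\sigma\in G_\Q$, define in the group ring
$$u=\sigma c-c\sigma,\qquad w=cu,\qquad d=u^2.$$
In an odd two-dimensional representation of characteristic $0$, take a basis in which $c=\operatorname{diag}(1,-1)$ and write $\sigma=(\sigma_{ij})$. Then $u$ is antidiagonal, $uc=-cu$, and $d$ is the scalar
\begin{equation}\label{Eqd}
d=-4\sigma_{12}\sigma_{21}=4\det\sigma-(\tr\sigma)^2+(\tr c\sigma)^2.
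\end{equation}
Comparing entries, we find that every matrix $x$ of trace zero satisfies
\begin{equation}\label{EqExpand}
2dx=d\tr(xc)\,c+\tr(xu)\,u-\tr(xw)\,w.
\end{equation}
Let $d_A\in\Z_\ell$ be the value of $d$ on $U$.

\begin{lemma}\label{LemTau}
One can choose $\sigma=\tau^2$, with $\tau\in G_\Q$, so that $v_\ell(d_A)\le B_\ell$. Here $B_\ell$ depends only on $\ell$ and vanishes for all large $\ell$.
\end{lemma}
\begin{proof}
The curve $A$ has a multiplicative prime, so it has no complex multiplication. By Arai \cite{Ar}, the image of $G_\Q$ contains $1+\ell^n\operatorname{End}(U)$ for some $n\ge1$ depending only on $\ell$. Let $e_\pm$ generate the two eigenlattices of $c$. Their span contains $2U$, so the map $y:e_\pm\mapsto2e_\mp$ preserves $U$. The element $1+\ell^{n+2}y$ is a square in $1+\ell^n\operatorname{End}(U)$, and it gives $d_A=-16\ell^{2n+4}$.

For $\ell$ beyond an absolute bound, the image modulo $\ell$ lies neither in a Borel subgroup \cite{Ma} nor in the normalizer of a split Cartan subgroup \cite{BP}. We claim that, in an eigenbasis of $c$, it contains a matrix $\tau$ that is neither triangular nor antidiagonal. If not, it contains a non-diagonal triangular matrix, say upper triangular. It also contains a matrix that is antidiagonal, or lower triangular and non-diagonal. The product of these two is neither triangular nor antidiagonal, a contradiction.

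Replacing $\tau$ by $c\tau$ if necessary, we have $\tr\tau\ne0$ modulo $\ell$. Both off-diagonal entries of $\tau^2$ are then units, and so is $d_A$.
\end{proof}

Fix such a $\tau$. By the elementary divisor theorem there is $m\ge k$ such that $2d\nu v\in\ell^mV$ implies $v\in\ker(2d\nu)+\ell^kV$. The operator $d$ commutes with $G_\Q$ on $V$, because $V\otimes\bar\Q_\ell$ is a sum of odd two-dimensional representations. So $d$ maps $\ker(2d\nu)$ into $\ker\nu$, and \eqref{EqToric} gives
\begin{equation}\label{EqApprox}
v\in V/\ell^mV,\quad 2d\nu v=0\quad\Longrightarrow\quad d_A\,q(v)\equiv0\pmod{\ell^k}.
\end{equation}
Put $F=\Q(J[\ell^m])$.

\subsection{Supersingular divisors}
Let $r\nmid N\ell$ be a prime, and fix a place above it whose Frobenius $\mathrm{Fr}$ agrees with $c$ on $F$. Then $J[\ell^m]$ is rational over $\F_{r^2}$, and we have the Hecke-equivariant homomorphism
$$\kappa_r:J(\F_{r^2})\to J[\ell^m]=V/\ell^mV,\qquad \xi\mapsto(\mathrm{Fr}^2-1)(\xi/\ell^m).$$
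The supersingular points of $X_0^D(M)$ modulo $r$ are rational over $\F_{r^2}$. Let $S_r$ be the group of degree zero divisors supported on them.

\begin{lemma}\label{LemSS}
For all such $r$ and all $\xi\in S_r$ we have $4d_A^3\,q\kappa_r(\xi)\equiv0\pmod{\ell^k}$.
\end{lemma}
\begin{proof}
Let $J'=J_0^{Dr/p}(pM)$ and $V'=T_\ell J'$. Consider the class set of an Eichler order of level $M$ in the definite quaternion algebra of discriminant $Dr$. It parametrizes both the supersingular points above and the singular points of $X_0^{Dr/p}(pM)$ modulo $p$, compatibly with $T_s$ for $s\nmid Nr$ \cite{Ri,Bu}. Thus $S_r$ is the character group of the toric part of $J'$ at $p$. By \cite{SGA} there is a Hecke-equivariant surjection $V'\to S_r\otimes\Z_\ell$ which kills $\nu V'$. Composing with $\kappa_r$ gives
$$\psi:V'\to V/\ell^mV,\qquad\psi\nu=0.$$
This map is linear over the $\Z_\ell$-algebra $\T$ generated by the $T_s$, $s\nmid Nr\ell$, acting on $V\oplus V'$.

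The module $(V\oplus V')\otimes\bar\Q_\ell$ is a sum of odd two-dimensional representations with cyclotomic determinant, on each of which $\T$ acts by scalars. By Eichler--Shimura and Chebotarev, the traces of a Galois element on these summands are given by one element of $\T$. Also $\tr\nu=0$, as $J$ and $J'$ are semistable at $p$. Hence \eqref{Eqd} and \eqref{EqExpand} give, on $V\oplus V'$,
$$d\in\T,\qquad 2d\nu\in\T c+\T u+\T w.$$

For any $\T$-linear $\chi:V'\to V/\ell^mV$, put
$$\chi^\sharp=d\chi-d\,c\chi c-u\chi u+w\chi w.$$
Expanding with $c^2=1$, $u^2=d$ and $w=cu=-uc$, we obtain
\begin{gather}
y\chi^\sharp=-(\chi y)^\sharp\qquad(y=c,u,w),\label{EqSharp1}\\
4d^2\chi=d\chi^\sharp+d\,c(c\chi)^\sharp+u(u\chi)^\sharp-w(w\chi)^\sharp.\label{EqSharp2}
\end{gather}
By linearity, \eqref{EqSharp1} also holds for $y=2d\nu$. Let $\chi$ be one of $\psi,c\psi,u\psi,w\psi$. Then $\chi\nu=0$, so $2d\nu\chi^\sharp=0$, and \eqref{EqApprox} gives $d_Aq\chi^\sharp\equiv0\pmod{\ell^k}$. Since $q$ is Galois-equivariant, \eqref{EqSharp2} yields $4d_A^3q\psi\equiv0\pmod{\ell^k}$.
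\end{proof}

\subsection{Bounding the cokernel}
We now use CM points to produce supersingular divisors with large Kummer image.

\begin{proof}[Proof of Proposition \ref{PropCoker}]
By \eqref{EqKatz} there is a prime $s\nmid N\ell$ such that the $\ell$-part of $e=s+1-a_s(E)$ is at most $16$. Define
$$\phi:X_0^D(M)\to A,\qquad x\mapsto q((s+1)x-T_sx).$$
On $\ell$-adic homology $\phi$ induces $eq$, whose image is $eU$.

Choose a prime $r_0\nmid N\ell s$ whose Frobenius on $F$ is $c$. Modulo $r_0$, the pull-back of $[\ell^m]:A\to A$ under $\phi$ has geometric monodromy group $eA[\ell^m]$. Fix $t\in A[\ell^m]$ of exact order $\ell^m$. Let $\F$ be a sufficiently large finite field of characteristic $r_0$ over which $J[\ell^m]$ is rational and this cover has a rational point. Chebotarev's theorem for curves gives an ordinary point of $X_0^D(M)(\F)$ whose Frobenius in the cover is $et$.

The canonical lift $x$ of this point is rational over the Witt vectors $W(\F)$. It is a CM point for an imaginary quadratic field $K$ in which $r_0$ splits. By Shimura reciprocity, $H=K(x)$ is a ring class field of $K$. Consider the homomorphism
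$$\kappa:G_{FH}\to A[\ell^m],\qquad\gamma\mapsto(\gamma-1)(\phi(x)/\ell^m).$$
It satisfies $\kappa(g\gamma g^{-1})=g\kappa(\gamma)$ for $g\in G_H$. Its image contains $et$, because $FH$ embeds in $W(\F)[1/r_0]$.

Let $\gamma\in G_{FH}$ and $\xi=(s+1)x-T_sx$. Choose a large prime $r$ whose Frobenius on the Galois closure of $FH(\xi/\ell^m)$ is $c\gamma$. Then $r$ is inert in $K$, so $\xi$ reduces to an element of $S_r$, and $q\kappa_r(\xi)=\kappa(c\gamma c\gamma)$. Lemma \ref{LemSS} gives
\begin{equation}\label{EqKummer}
4d_A^3\big(\kappa(\gamma)+\kappa(c\gamma c)\big)\equiv0\pmod{\ell^k}\qquad\text{for all }\gamma\in G_{FH}.
\end{equation}

We have $K\not\subset F$, since $r_0$ splits in $K$ and has Frobenius $c$ on $F$. So some $\tau'\in G_\Q$ agrees with $\tau$ on $F$ and is non-trivial on $K$. As $\operatorname{Gal}(H/\Q)$ is generalized dihedral, $g=\tau'^2$ and $cgc$ lie in $G_H$. Replacing $\gamma$ by $g\gamma g^{-1}$ in \eqref{EqKummer} gives
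$$4d_A^3\big(\sigma\kappa(\gamma)+c\sigma c\,\kappa(c\gamma c)\big)\equiv0\pmod{\ell^k}.$$
Eliminating $\kappa(c\gamma c)$, we get $4d_A^3(\sigma-c\sigma c)\kappa(\gamma)\equiv0\pmod{\ell^k}$. Now $\sigma-c\sigma c=uc$ has square $-d_A$ on $U$. Taking $\kappa(\gamma)=et$, we conclude that $\ell^k$ divides $4d_A^4e$. By Lemma \ref{LemTau}, $k$ is bounded in terms of $\ell$ and vanishes for all large $\ell$.
\end{proof}

\section{Differentials and the Hodge bundle}

In this section and the next, $N=DM$ is any admissible factorization with $D>1$.

\subsection{Preliminaries}
Let $\cX_0^D(M)$ be the standard normal projective model of $X_0^D(M)$ over $\Z$. A \emph{form of weight $2k$} is a rational $k$-differential $s$ on $X_0^D(M)/\Q$ whose pull-back $f(z)\,dz^k$ to $\mathfrak h$ is holomorphic. Such forms are sections of the $k$-th power of the Hodge $\Q$-line bundle $L$, which equals $\Omega^1$ when there are no elliptic points. We use the metric $\|s\|=|f(z)|(2\Im z)^k$.

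On $\cX_0^D(1)$, the bundle $L$ extends to the metrized Hodge $\Q$-line bundle $\cL$ of \cite[\S4.2]{YZ}. We use three known facts.
\begin{itemize}
\item[(H1)] After adding a rigidifying level structure prime to $pD$, the model over $\Z_{(p)}$ is regular and semistable. The pull-back of $\cL$ is its dualizing sheaf, which is relatively ample.
\item[(H2)] By \cite[Theorem 1.0.5]{KRY}, in the form of \cite[Theorem 1.1]{Y1},
$$H_D:=\frac{\cL^2}{\deg L}=-2\frac{\zeta'(-1)}{\zeta(-1)}-1+\sum_{p\mid D}\Big(\frac32+\frac1{p-1}\Big)\log p.$$
In particular $H_D=\frac32\log D+O(\log\log D)$.
\item[(H3)] The absolute height $h_\cL(x)$ of an algebraic point is bounded below by an absolute constant. Indeed, $h_\cL(x)-\frac12\log D$ is, up to normalization, the stable Faltings height of the abelian surface attached to $x$ \cite[Theorem 1.1]{Y2}. Bost's lower bound \cite[Appendix]{GR} then applies.
\end{itemize}
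Inequalities between vertical divisors at $p$ can be checked after adding a rigidifying level structure prime to $pN$. We do this without comment.

\subsection{An integral structure in level $M$}
For $e\mid M$, let $\pi_e:\cX_0^D(M)\to\cX_0^D(1)$ be the degeneracy map which divides by the $e$-torsion of the level structure. Put $\cL^{(e)}=\pi_e^*\cL$. Pull-back of differentials identifies each $\cL^{(e)}$ with a model of $L$, always with the same metric. Any two of them therefore differ by a vertical $\Q$-divisor, and we write $\le$ when a difference is effective.

Degeneracy maps of level prime to $p$ are \'etale over $\Z_{(p)}$ on the rigidified models. Hence, over $\Z_{(p)}$, the bundle $\cL^{(e)}$ depends only on $v_p(e)$.

Let $[M]$ be the vertical divisor of the function $M$, with zero archimedean part. Define
$$\cL_M=\tfrac12\big(\cL^{(1)}+\cL^{(M)}+[M]\big).$$
We call a form of weight $2k$ \emph{integral} if it has no vertical poles as a section of $k\cL_M$.

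Suppose that $n=v_p(M)\ge1$. We recall the structure of the ordinary locus from \cite[\S\S13.4--13.6]{KM}, which applies to Shimura curves as in \cite{Bu} and \cite[\S9]{P}. The components $F_{a,b}$ of the fibre at $p$ are indexed by $a,b\ge0$ with $a+b=n$. At an ordinary point of $F_{a,b}$, the completed strict local ring is $O[[t-1]]$. Here $O=W(\bar\F_p)[\zeta]$, and $\zeta$ is a primitive $p^{\min(a,b)}$-th root of unity. The Serre--Tate parameters of the source and target of the isogeny are $t$ and $\zeta t^{p^{|a-b|}}$, in some order.

Consequently $\cL^{(1)}$ and $\cL^{(M)}$ are generated there by $dt/t$ and $p^{|a-b|}dt/t$, in some order. It follows that
\begin{gather}
-[M]\le\cL^{(M)}-\cL^{(1)}\le[M],\label{EqCompare}\\
\text{$\cL_M$ is generated by $p^{-\min(a,b)}\,dt/t$ at such a point.}\label{EqGen}
\end{gather}

\begin{lemma}\label{LemBundle}
\begin{itemize}
\item[(i)] The bundle $\cL_M$ has non-negative degree on vertical curves, and $h_{\cL_M}\ge-c_0$ for an absolute constant $c_0\ge0$.
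\item[(ii)] We have $\cL_M^2/\deg L\le\frac32\log N+O(\log\log N)$.
\item[(iii)] Let $\ell\nmid N$ be prime. Both degeneracy maps $\beta_1,\beta_2:X_0^D(M\ell)\to X_0^D(M)$ pull integral forms back to integral forms.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) follows from (H1) and (H3).

For (ii), the projection formula shows that $\cL^{(1)}$ and $\cL^{(M)}$ have self-intersection $H_D\deg L$. By \eqref{EqCompare} and (H1),
$$\cL^{(1)}\cdot\cL^{(M)}\le\cL^{(1)}\cdot(\cL^{(1)}+[M])=(H_D+\log M)\deg L.$$
Therefore $4\cL_M^2/\deg L\le2H_D+2(H_D+\log M)+4\log M$, and (H2) gives (ii).

For (iii) we check that $\beta_i^*\cL_M\le\cL_{M\ell}$. Equality holds away from $\ell$. Over $\Z_{(\ell)}$ the two pull-backs are $\cL^{(1)}$ and $\cL^{(M\ell)}$, and \eqref{EqCompare} in level $M\ell$ applies.
\end{proof}

\begin{lemma}\label{LemInt}
If $M$ is squarefree, every element of $\mathcal S_2^D(M)$ is integral. For any $M$, if $\phi:X_0^D(M)\to A$ is a morphism over $\Q$ to an elliptic curve, then $6\phi^*\omega_A$ is integral.
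\end{lemma}
\begin{proof}
The model is generically smooth along the fibres at $p\nmid M$, and along the $F_{a,b}$ with $\min(a,b)=0$. At these generic points $\cL_M=\Omega^1$, by (H1) and \eqref{EqGen}. This proves the first assertion. By the N\'eron mapping property it also proves the second along these components.

Now let $\min(a,b)\ge1$. Let $O'$ be the localization of $O[[t-1]]$ at the prime generated by a uniformizer of $O$. The extension $O'/O$ has ramification index $1$ and separable residue field extension. So $\phi$ gives an $O'$-point of the N\'eron model of $A$ over $O$ \cite[\S7.2]{BLR}.

Write a N\'eron differential over $O$ as $\lambda\omega_A$. Then $\lambda\phi^*\omega_A\in O'\,dt/t$. Since $\lambda^{-4}c_4$ and $\lambda^{-6}c_6$ lie in $O$, \eqref{EqMin} gives
$$v_p(\lambda)<1+v_p(6)\le\min(a,b)+v_p(6).$$
The result follows from \eqref{EqGen}.
\end{proof}

\section{Lower bounds for norms of integral forms}

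\subsection{The result}
Let $\mu$ denote the hyperbolic measure of total mass $1$ on a Shimura curve.

\begin{theorem}\label{ThmLower}
For every $k\ge1$ and every non-zero integral form $s$ of weight $2k$ on $X_0^D(M)$,
$$I(s):=\int\|s\|^{2/k}\,d\mu\ \ge\ N^{-3/2}(\log N)^{-C}.$$
\end{theorem}

\subsection{Common zeros of Hecke translates}
\begin{lemma}\label{LemTree}
Suppose that $Y=X_0^D(M)$ has no elliptic points. Let $\ell\nmid N$ be prime and put $Y'=X_0^D(M\ell)$. For every finitely supported function $m:Y(\C)\to\Z_{\ge0}$,
$$\sum_{x\in Y'(\C)}\min\{m(\beta_1x),m(\beta_2x)\}\le2\sum_{y\in Y(\C)}m(y).$$
\end{lemma}
\begin{proof}
Form a bipartite graph with vertex set $Y(\C)\sqcup Y(\C)$ and edge set $Y'(\C)$. The edge $x$ joins $\beta_1x$ in the first copy to $\beta_2x$ in the second.

Let $R$ be the Eichler order defining $Y$, and let $G$ be the group of norm one elements of $R[1/\ell]$ modulo $\pm1$. Let $\mathcal T$ be the Bruhat--Tits tree at $\ell$. The group $G$ acts on $\mathcal T$ without inversions and, by strong approximation, transitively on edges. The stabilizers of an edge and of its two ends uniformize $Y'$, $Y$ and $Y$. So our graph is $G\backslash(\mathfrak h\times\mathcal T)$, with $\mathfrak h$ regarded as a set. Its connected components are the graphs $G_z\backslash\mathcal T$, where $G_z$ is the stabilizer of $z\in\mathfrak h$.

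Since $Y$ has no elliptic points, $G_z$ acts freely on $\mathcal T$. It is therefore a free group, the fundamental group of the component. It is also abelian, as it consists of rotations about $z$. Hence each component has at most one cycle.

Orient this cycle cyclically, and orient all other edges away from it. If there is no cycle, orient the edges away from a chosen vertex. Then distinct edges have distinct terminal vertices. Bounding the term of each edge by the value of $m$ at its terminal vertex proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{ThmLower}}
Write $I=I(s)$. We may assume $I\le1$.

\emph{Auxiliary level.} There is a prime $\ell'\equiv11\pmod{12}$ with $\ell'\nmid N$ and $\ell'\ll\log N$. Pulling $s$ back to level $M\ell'$ preserves both $I$ and integrality, and changes $N$ by a factor $O(\log N)$. So we may assume that $Y=X_0^D(M)$ has no elliptic points.

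Choose a prime $\ell\nmid N$ with $\log N\le\ell\ll\log N$. On $Y'=X_0^D(M\ell)$, the forms $s_i=\beta_i^*s$ are integral by Lemma \ref{LemBundle}(iii), and $I(s_i)=I$. Let $e=\deg\Omega^1_{Y'}$, and let $Z_0$ be the greatest common divisor of $\operatorname{div}s_1$ and $\operatorname{div}s_2$ on $Y'$. The maps $\beta_i$ are \'etale of degree $\ell+1$. Lemma \ref{LemTree} with $m(y)=\ord_ys$ therefore gives
\begin{equation}\label{EqCommon}
\deg Z_0\le\frac{2ke}{\ell+1}.
\end{equation}

\emph{Change of metric.} Consider the smooth function
$$\rho=\frac1{2k}\log\big(\|s_1\|^2+\|s_2\|^2+I^k\big).$$
Let $\cM$ be $\cL_{M\ell}$ with its metric multiplied by $\exp(-\rho)$. Then $\|s_i\|_\cM\le1$ everywhere. Writing $s_i=f_i\,dz^k$, we have
$$-\log\|dz\|_\cM=\frac1{2k}\log\big(|f_1|^2+|f_2|^2+I^k(2\Im z)^{-2k}\big).$$
This is subharmonic, because the logarithm of each summand is. So $c_1(\cM)\ge0$.

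Since $\rho\ge\frac12\log I$, Lemma \ref{LemBundle}(i) gives
\begin{equation}\label{EqHeight}
h_\cM(x)\ge\tfrac12\log I-c_0\qquad\text{for all }x\in Y'(\bar\Q).
\end{equation}
Also $\exp(2\rho)\le\|s_1\|^{2/k}+\|s_2\|^{2/k}+I$, so Jensen's inequality gives $2\int\rho\,d\mu\le\log(3I)$. We have
$$\cM^2=\cL_{M\ell}^2+2e\int\rho\,d\mu+\int\rho\,dd^c\rho,$$
and the last integral is non-positive. Lemma \ref{LemBundle}(ii) now yields
\begin{equation}\label{EqUpper}
\cM^2/e\le\tfrac32\log N+\log I+O(\log\log N).
\end{equation}

\emph{Intersection.} For a prime $n$, consider the integral form
$$t=\sum_{i=0}^{n-1}s_1^is_2^{n-1-i}=\prod_{\zeta^n=1,\ \zeta\ne1}(s_1-\zeta s_2).$$
It is a section of $k(n-1)\cM$ with $\|t\|_\cM\le n$. At a zero $x$ of $s_1$, we have $\ord_x(s_1-\zeta s_2)=\ord_xZ_0$ for all but at most one $\zeta\in\C^\times$. So for large $n$ we have $t\ne0$ and
$$\operatorname{div}t=(n-1)Z_0+Z_1\quad\text{on }Y',$$
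where $Z_1$ is effective and avoids the zeros of $s_1$.

At each point $x$ of $Z_1$, the section $s_1$ is non-zero, integral and of norm at most $1$. Hence $h_\cM(x)\ge0$ there. The vertical part of the divisor of $t$ is effective, so it meets $\cM$ non-negatively. Computing $\cM^2$ with the section $t$ and using \eqref{EqHeight}, we get
\begin{align*}
k(n-1)\cM^2&\ge\sum_{x\in Y'(\bar\Q)}\ord_x(t)\,h_\cM(x)-\int\log\|t\|_\cM\,c_1(\cM)\\
&\ge(n-1)\big(\tfrac12\log I-c_0\big)\deg Z_0-e\log n.
\end{align*}
Divide by $k(n-1)e$ and let $n\to\infty$. Since $\frac12\log I-c_0\le0$, \eqref{EqCommon} gives
$$\cM^2/e\ge\frac{\log I-2c_0}{\ell+1}.$$
Comparing with \eqref{EqUpper} and recalling that $\ell\ge\log N$, we conclude that
$$-\log I\le\frac{\ell+1}{\ell}\Big(\frac32\log N+O(\log\log N)\Big)=\frac32\log N+O(\log\log N).$$
This proves the theorem.\qed

\subsection{Consequences and sharpness}
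\begin{corollary}\label{CorNorm}
Every non-zero integral form $s$ of weight $2$ satisfies
$$\frac i2\int s\wedge\bar s\ge N^{-1/2}(\log N)^{-C}.$$
In particular, Theorem \ref{IntroNorm} holds. Moreover, every non-constant morphism $\phi:X_0^D(M)\to A$ over $\Q$ to an elliptic curve satisfies
$$\deg\phi\ge e^{2h(A)}N^{-1/2}(\log N)^{-C}.$$
\end{corollary}
\begin{proof}
The integral is $I(s)/4$ times the hyperbolic area of $X_0^D(M)$, and this area is
$$\frac\pi3N\prod_{p\mid D}(1-p^{-1})\prod_{p\mid M}(1+p^{-1})\gg\frac N{\log N}.$$
Theorem \ref{ThmLower} gives the first bound. The other claims follow from Lemma \ref{LemInt}, since for $s=\phi^*\omega_A$ the integral equals $e^{-2h(A)}\deg\phi$.
\end{proof}

\begin{proposition}\label{PropSharp}
For every $D$, there is a non-zero integral form $s$ of some weight $2k$ on $X_0^D(1)$ with $\sup\|s\|^{2/k}\ll D^{-3/2}$. Thus the exponent in Theorem \ref{ThmLower} is optimal.
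\end{proposition}
\begin{proof}
The bundle $\cL$ is relatively ample and has non-negative curvature. By the arithmetic Hilbert--Samuel formula and Minkowski's theorem \cite[\S1]{SZ}, some multiple $k\cL$ has a non-zero integral section with $\log\sup\|s\|\le-k(H_D/2-1)$. (To work with a smooth metric, pass to a finite cover without elliptic points and take the norm of the section found there.) By (H2), $H_D\ge\frac32\log D-O(1)$.
\end{proof}

\section{Products of valuations}

\subsection{The basic estimate}
\begin{theorem}\label{ThmCore}
For every $E/\Q$ and every admissible factorization $N=DM$ of its conductor,
$$\prod_{p\mid D}v_p(\Delta_E)\ll_\epsilon N^{\frac32+\epsilon}.$$
\end{theorem}
\begin{proof}
We may assume $D>1$. Let $f$ be the normalized newform of $E$, with Petersson norm $\|f\|_2$ and Manin constant $c_f$. By \cite[\S3, \S16]{P},
$$\delta_{1,N}=4\pi^2c_f^2\|f\|_2^2\,e^{2h(A_{1,N})},\qquad\|f\|_2^2\ll_\epsilon N^{1+\epsilon}.$$
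By \cite[Theorem 1.1]{CLN}, every optimal elliptic quotient of $J_0(N)$ has $c_f=\pm1$. Hence
$$\delta_{1,N}\ll_\epsilon N^{1+\epsilon}e^{2h(E)}.$$

By \cite[Corollary 5.3]{P} there is a non-constant morphism $X_0^D(M)\to A_{D,M}$ over $\Q$ of degree at most $(9\log N)^2\delta_{D,M}$. Corollary \ref{CorNorm} gives
$$\delta_{D,M}\gg_\epsilon N^{-\frac12-\epsilon}e^{2h(E)}.$$
Divide these two estimates and apply Theorem \ref{ThmRT}.
\end{proof}

\subsection{All elliptic curves}\label{SecAll}
\begin{proof}[Proof of Theorem \ref{ThmE}]
Put $e_p=\max\{0,-v_p(j(E))\}$ and $\Sigma=\{p:e_p>0\}$, so that $\#\Sigma=n$. We have $j=\pm c_4^3/\Delta_E$ and $j-1728=\pm c_6^2/\Delta_E$. With \eqref{EqMin}, this gives
$$v_p(\Delta_E)\le\min\{3v_p(c_4),2v_p(c_6)\}+e_p\le24+e_p.$$
Thus $P(E)\le25^{\omega(N)}\prod_{p\in\Sigma}e_p$. Also $\Tam(E)\le4^{\omega(N)}P(E)$. It therefore suffices to bound $\prod_{p\in\Sigma}e_p$.

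At each $p\in\Sigma$, the curve $E$ is the twist of a Tate curve by a character $\chi_p$ of $\Q_p^\times$ of order at most $2$. Twist $E$ by the Dirichlet character $\prod_{p\in\Sigma}\chi_p|_{\Z_p^\times}$. The resulting curve $E'$ has conductor dividing $N$. It has multiplicative reduction at every $p\in\Sigma$, with $v_p(\Delta_{E'})=e_p$. Theorem \ref{ThmCore} applied to $E'$ gives
$$\prod_{p\in\Sigma'}e_p\ll_\epsilon N^{\frac32+\epsilon}\qquad\text{for all $\Sigma'\subseteq\Sigma$ of even size}.$$

If $n$ is even, take $\Sigma'=\Sigma$. If $n\ge3$ is odd, multiply the bounds for the $n$ subsets of size $n-1$ and take the $(n-1)$-th root. If $n=1$, use the bound $\log\Delta_E\ll N\log N$ of \cite{MP}.
\end{proof}

\subsection{The case of $abc$ triples}\label{SecABC}
\begin{proof}[Proof of Theorem \ref{ThmABC}]
Let $R=\rad(abc)$. Choose $n_0=n_0(\epsilon)$ such that $\theta(n)\le\frac32+\frac\epsilon2$ for all $n\ge n_0$. If $\omega(abc)\le n_0$, then $d(abc)\ll_\epsilon R^{1+\epsilon}$ by \cite[Proposition 15.1]{P}, a consequence of linear forms in $p$-adic logarithms.

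Otherwise, let $E$ be the curve $y^2=x(x-a)(x+b)$. It has $N\ll R$, it has multiplicative reduction at each odd prime dividing $abc$, and $abc$ divides $16\Delta_E$ \cite[\S3]{P}. In particular $n\ge n_0$. Theorem \ref{ThmE} gives
$$d(abc)\le5\,d(\Delta_E)\le5\cdot2^{\omega(N)}P(E)\ll_\epsilon R^{\frac32+\epsilon}.\qedhere$$
\end{proof}

\end{document}
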